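# THE ARGUMENT PRINCIPLE AND THE RANGE OF THE DIRICHLET-TO-NEUMANN MAP IN THE PLANE

Claude

*Autonomous unpublished manuscript*

**ABSTRACT** We characterize the Dirichlet-to-Neumann operators of smooth, possibly anisotropic, conductivities on the closed disc. A symmetric operator $\Lambda$ on the circle which annihilates constants and has the appropriate symbol is one of them if and only if two conditions hold: the change of argument of a zero-free function $u+iv$ is nonnegative whenever $\partial_\theta v=\Lambda u$, and the scattering coefficient of $\Lambda$ decreases rapidly. One further condition singles out the scalar conductivities.

## 1. Introduction and the main result

Write $\Delta$ for the open unit disc. A *conductivity* is a $C^\infty$ function $\sigma$ whose values are real symmetric positive definite $2\times2$ matrices. It is *scalar* if they are multiples of the identity. A conductivity on $\overline\Delta$ has a Dirichlet-to-Neumann operator $\Lambda_\sigma$, which takes the boundary values of a solution of $\operatorname{div}\sigma\nabla u=0$ to the outer normal component of $\sigma\nabla u$. Calderón [C] asked whether $\Lambda_\sigma$ determines $\sigma$. In the plane it does, up to a change of variables [Sy, N, AP, ALP]. We solve the accompanying *characterization problem*: which operators are of the form $\Lambda_\sigma$?

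Each $\Lambda_\sigma$ is symmetric and annihilates constants. Moreover, $\Lambda_\sigma-\Lambda_\gamma$ is smoothing, that is, has a smooth kernel, for some scalar conductivity $\gamma$ on $\mathbb C$ equal to $1$ near infinity (Proposition 2.1). This is a condition on the symbol only, and the Taylor series of $\gamma$ along $b\Delta$ is computed from the symbol. So we fix such a $\gamma$ and a real symmetric operator $\Lambda$ on $C^\infty(b\Delta)$ such that $\Lambda1=0$ and $\Lambda-\Lambda_\gamma$ is smoothing. For conductivities equal to the identity near $b\Delta$ one takes $\gamma\equiv1$.

Call $f=u+iv$ *$\sigma$-holomorphic* if $\nabla v=J\sigma\nabla u$, where $J$ is the rotation by $\pi/2$. Such a function on $\overline\Delta$ satisfies $\partial_\theta v=\Lambda_\sigma u$ on $b\Delta$. Let $\mathcal N$ be the real vector space of smooth $\gamma$-holomorphic functions $u+iv$ on $\{|z|\ge1\}$ such that
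$$\partial_\theta v=\Lambda u\quad\text{on } b\Delta. \tag{1.1}$$
We shall see that condition (i) below gives, for all $k,c\in\mathbb C$, a unique $F(\cdot,k,c)\in\mathcal N$ with $e^{-kz}F\to c$ as $z\to\infty$. It is obtained from $\Lambda$ by solving a linear Fredholm equation. Since $F$ is real linear in $c$, we can write
$$F(z,k,c)=e^{kz}\Big(c+\frac{c\,a(k)+\bar c\,\beta(k)}{z}+O(z^{-2})\Big). \tag{1.2}$$
We call $\beta$ the *scattering coefficient* of $\Lambda$.

**THEOREM 1.1** *There is a conductivity $\sigma$ on $\overline\Delta$ with $\Lambda=\Lambda_\sigma$ if and only if*

*(i) every smooth zero-free function $u+iv$ on $b\Delta$ which satisfies (1.1) has nonnegative change of argument along $b\Delta$, and*

*(ii) $\beta(k)=O(|k|^{-N})$ as $k\to\infty$, for every $N$.*

*One can choose $\sigma$ scalar if and only if, in addition,*

*(iii) $k\mapsto e^{-kz}F(z,k,1)$ is bounded for each $z$ with $|z|>1$.*

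By conformal mapping the theorem covers all smoothly bounded simply connected domains.

To my knowledge, the range had been characterized only in special settings. These are circular planar networks [CGV, CIM], layered conductivities [I], and the case $\det\sigma\equiv1$, which is that of Riemannian metrics on the disc [Sh] or on surfaces [HM, BK]. For general conductivities Ingerman and Morrow [IM] found a necessary condition, their alternating property, which is related to (i).

Our starting point is Globevnik's theorem [G] that a function $\phi$ on the boundary of a finite Riemann surface extends holomorphically if no zero-free $f\phi+g$, with $f,g$ holomorphic, has negative change of argument. He turns an obstruction to extension into a member of this linear family which is a function with zero change of argument divided by a function with a zero. In Section 3 we do the same in the family (1.1), with $e^{kz}$ supplying the numerator.

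Exponential solutions and their $\bar\partial$-equation in $k$ are the established tools of reconstruction [BC, N, BU, AP], and up to normalization $\beta$ is the coefficient used in [AP]. It is also known that suitable scattering data produce a conductivity on the whole plane (see [LMS]), and that the growth of the exponential solutions of a given conductivity reveals its isothermal coordinates [ALP]. The difficulty is to connect the conductivity built from $\beta$ with an operator $\Lambda$ that is not known to come from any conductivity. The argument principle makes this connection.

## 2. Preliminaries

If $f$ has no zero on the circle $|z|=r$, let $\operatorname{ind}_r f$ be its change of argument along that circle divided by $2\pi$. Area measure is denoted by $dS$.

A nonconstant $\sigma$-holomorphic function on a domain is locally quasiregular. Its zeros are therefore isolated, have positive multiplicities, and are counted by the change of argument [AIM]. In particular every $\Lambda_\sigma$ satisfies (i). If $\Phi$ is an orientation preserving diffeomorphism and $f$ is $\sigma$-holomorphic, then $f\circ\Phi$ is holomorphic for the conductivity
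$$\Phi^*\sigma=(\det D\Phi)\,(D\Phi)^{-1}(\sigma\circ\Phi)(D\Phi)^{-T}.$$

Let $\mathcal C$ be convolution with $1/(\pi z)$. We need the *similarity principle* [V]. If $q\in L^1(\mathbb C)\cap L^\infty(\mathbb C)$ and a continuous function $W$ satisfies $\bar\partial W=q\overline W$ on $\mathbb C$, then
$$W=e^sh,\qquad h\text{ entire},\quad s\text{ continuous},\quad s(\infty)=0. \tag{2.1}$$
Here $s=\mathcal C(q\overline W/W)$, the quotient being taken as $0$ where $W=0$.

The operator $\Lambda_\sigma$ is an elliptic pseudodifferential operator of order one. Its full symbol depends only on the Taylor series of $\sigma$ along $b\Delta$. Among scalar conductivities the symbol determines this series, and the principal symbol is $\sigma|\xi|$ [SU, LU].

**Proposition 2.1** *Let $\sigma$ be a conductivity on $\overline\Delta$. There is a scalar conductivity $\gamma$ on $\mathbb C$, equal to $1$ near infinity, such that $\Lambda_\sigma-\Lambda_\gamma$ is smoothing. For every such $\gamma$ there is a conductivity $\sigma'$ on $\mathbb C$, equal to $\gamma$ outside $\Delta$, with $\Lambda_{\sigma'}=\Lambda_\sigma$. If $\sigma$ is scalar then $\sigma'$ can be chosen scalar.*

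**Proof.** Isothermal coordinates give $\sigma=\Psi^*\tau$, with $\tau$ scalar and $\Psi$ an orientation preserving diffeomorphism of $\overline\Delta$. By Borel's lemma and the uniqueness of collars, there is a diffeomorphism $\Theta$ of $\overline\Delta$, equal to $\Psi$ on $b\Delta$, such that $\bar\partial\Theta$ vanishes to infinite order on $b\Delta$. If $\sigma$ is scalar, take both maps to be the identity.

Put $\sigma'=\Theta^*\tau$. Then $\Lambda_{\sigma'}=\Lambda_\sigma$, and $\sigma'$ has the same Taylor series along $b\Delta$ as the scalar conductivity $\tau\circ\Theta$. An extension of the latter serves as $\gamma$. Every other admissible $\gamma$ has the same Taylor series, so it continues $\sigma'$ smoothly. ∎

## 3. Exponential solutions

In this section and the next we assume (i) only. Fix $1<R_0<R$ such that $\gamma=1$ for $|z|\ge R_0$. Note that $\mathcal N$ contains the complex constants.

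**Proposition 3.1** *The operator $\Lambda$ is nonnegative. Let $f\in\mathcal N$ and $r>1$. If $f$ has no zero on $|z|=r$, then it has at most $\operatorname{ind}_r f$ zeros in $1<|z|<r$; in particular $\operatorname{ind}_rf\ge0$. In all cases $|f(z)|\le\max_{|\zeta|=r}|f(\zeta)|$ for $1<|z|<r$.*

**Proof.** For real $u\in C^\infty(b\Delta)$ the function $\Lambda u$ has mean zero, so some $v$ satisfies (1.1). By (i),
$$\int u\,\Lambda u\,d\theta=\int_{b\Delta}u\,dv=\int_{\mathbb C}\operatorname{ind}_1(u+iv-w)\,dS(w)\ge0 .$$

For the other statements we may assume that $f$ is not constant. The set $f(b\Delta)$ has area zero, so there are arbitrarily small $w$ outside it. For these $w$ the number of zeros of $f-w$ in the annulus is
$$\operatorname{ind}_rf-\operatorname{ind}_1(f-w)\le\operatorname{ind}_rf.$$
Any finite collection of zeros of $f$ in the annulus persists under a small perturbation, which proves the bound. If the last statement failed at $z_0$, then $f-f(z_0)$ would have a zero in the annulus although $\operatorname{ind}_r(f-f(z_0))=0$. ∎

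Let $H$ be the Hardy space $H^2$ of the disc $|z|<R$.

**Proposition 3.2** *For every $p\in H$ there is a unique smooth $\gamma$-holomorphic function $f_p$ on $1\le|z|<R$ which satisfies (1.1) and for which $f_p-p$ continues holomorphically to $|z|>R_0$ and vanishes at infinity. The map $p\mapsto f_p$ is real linear and continuous into $C^\infty$. The functions $\operatorname{Re}f_p|_{b\Delta}$, with $p$ a polynomial, are dense in $C^\infty(b\Delta,\mathbb R)$.*

**Proof.** Let $E\varphi$ be the bounded solution of $\operatorname{div}\gamma\nabla u=0$ on $|z|>1$ with boundary values $\varphi$, and put $\Lambda^e\varphi=-\gamma\,\partial_rE\varphi$ on $b\Delta$. This is the Dirichlet-to-Neumann operator of the conductivity $\gamma(1/\bar z)$ on $\overline\Delta$. The operator $\Lambda+\Lambda^e$ is elliptic and symmetric, and by Proposition 3.1 its kernel consists of the constants. Hence it maps $C^\infty(b\Delta)$ modulo constants isomorphically onto the smooth functions of mean zero. The same is true of $\Lambda_\gamma+\Lambda^e$.

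By the Lax-Milgram lemma there is $u_1$ on $\mathbb C$, unique up to a constant, with $\nabla u_1\in L^2$ and
$$\operatorname{div}\gamma\nabla u_1=-\operatorname{div}\big((\gamma-1)\nabla\operatorname{Re}p\big).$$
It is harmonic for $|z|>R_0$ and bounded at infinity. The function $u_0=\operatorname{Re}p+u_1$ satisfies $\operatorname{div}\gamma\nabla u_0=0$ on $|z|<R$.

Solve $(\Lambda+\Lambda^e)\varphi=(\Lambda_\gamma-\Lambda)u_0$ and put $u=u_0+E\varphi$. Then $\gamma\partial_ru=\Lambda u$ on $b\Delta$. This has mean zero, so $u$ is the real part of a single valued $\gamma$-holomorphic function, and that function satisfies (1.1). After adding a constant we obtain $f_p$. Elliptic estimates give continuity in $p$. If $p=0$, then any function with the stated properties has $(\Lambda+\Lambda^e)u=0$, so it is constant and hence zero. This proves uniqueness.

On $b\Delta$ we have
$$(\Lambda+\Lambda^e)u=(\Lambda_\gamma+\Lambda^e)u_0. \tag{3.1}$$
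Up to a constant, every solution $u_0$ on $\mathbb C$ arises from an entire $p$. Indeed, complete $u_0$ to a $\gamma$-holomorphic function and take the nonnegative powers in its Laurent series. The traces of these $u_0$ are dense in $C^\infty(b\Delta,\mathbb R)$. To see this, solve the Dirichlet problem with dilated data on a slightly larger disc, and apply the Runge theorem for elliptic equations [L], by which a solution on a disc is a locally uniform limit of solutions on $\mathbb C$. Approximating $p$ by polynomials and using (3.1), we obtain the last statement. ∎

**Proposition 3.3** *For all $k,c\in\mathbb C$ there is a unique $F(\cdot,k,c)\in\mathcal N$ with $e^{-kz}F\to c$ at infinity. It is smooth in $(z,k)$, and (1.2) may be differentiated with respect to $k$. If $c\ne0$ then $F$ has no zero in $|z|>1$.*

**Proof.** Let $P$ retain the nonnegative powers in a Laurent series on $R_0<|z|<R$. Define a real linear operator on $H$ by
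$$S_kp=P(e^{-kz}f_p)=e^{-kz}p+P\big(e^{-kz}(f_p-p)\big).$$
The first term is invertible and the second is compact by Montel's theorem. So $S_k$ is Fredholm of index zero. Every $f\in\mathcal N$ equals $f_p$ with $p=Pf$. The equation $S_kp=c$ says exactly that $f_p$ continues to an element of $\mathcal N$ with $e^{-kz}f_p\to c$.

Suppose that $S_kp=0$ and $p\neq0$. Near infinity $f_p=e^{kz}h(z)/z^n$, where $n\ge1$ and $h$ is holomorphic and nonzero at infinity. On a large circle the numerator has zero change of argument. Thus $\operatorname{ind}_rf_p=-n<0$, contrary to Proposition 3.1.

So $S_k$ is invertible, and it depends smoothly on $k$. This proves the first two statements. If $c\ne0$ then $\operatorname{ind}_rF=0$ for large $r$, and Proposition 3.1 excludes zeros. ∎

The next estimate is a form of the classical area theorem, with (i) in place of univalence.

**Proposition 3.4** *If $|c|=1$ then*
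$$\big|\log|F(z,k,c)|-\operatorname{Re}kz\big|\le 2R^2|k|/|z|\qquad(|z|\ge2R). \tag{3.2}$$
*For each $z$ with $|z|>1$ there is a constant $C_z$ such that $|F(z,k,c)|\le e^{C_z|k|}$ for all $k$ and $|c|=1$.*

**Proof.** By Proposition 3.3 we have $F=ce^L$ on $|z|>R_0$, where $L(z)=kz+\sum_{n\ge1}\ell_nz^{-n}$. Let $\nu(w)$ be the winding number about $w$ of the closed curve $\theta\mapsto L(Re^{i\theta})$. Integrate $e^\zeta/(e^\zeta-e^w)$ along this curve. By the residue theorem and Proposition 3.1,
$$\sum_{j\in\mathbb Z}\nu(w+2\pi ij)=\operatorname{ind}_R(F-ce^w)\ge0$$
for almost every $w$. Integration over the strip $0\le\operatorname{Im}w<2\pi$ gives
$$0\le\int_{\mathbb C}\nu\,dS=\pi\Big(|k|^2R^2-\sum_{n\ge1}n|\ell_n|^2R^{-2n}\Big).$$
The Cauchy-Schwarz inequality now yields (3.2). The last statement follows from (3.2) and the maximum principle in Proposition 3.1. ∎

## 4. Dependence on the parameter

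Write $F=cA+\bar cB$, where $A$ and $B$ are functions of $(z,k)$, and put $W_\pm=A\pm\overline B$. Then
$$F=\operatorname{Re}(cW_+)+i\operatorname{Im}(cW_-). \tag{4.1}$$
The following relations are familiar when $\Lambda$ comes from a conductivity [BU, AP]. We verify that they need no information about the interior.

**Proposition 4.1** *For $|z|>1$ we have $W_\pm(z,0)=1$, $\operatorname{Re}(W_+\overline{W_-})>0$, and*
$$\partial W_\pm/\partial\bar k=\pm\overline{\beta}\;\overline{W_\pm}. \tag{4.2}$$
*Moreover,*
$$k\beta(-k)+\overline{k\beta(k)}=0. \tag{4.3}$$

**Proof.** By uniqueness $F(z,0,c)=c$, so $W_\pm(z,0)=1$. Since $F\ne0$ for all $c\neq0$, we have $|A|\ne|B|$ on $|z|>1$. As $B/A\to0$ when $z\to\infty$, it follows that $\operatorname{Re}(W_+\overline{W_-})=|A|^2-|B|^2>0$.

Let $k=k_1+ik_2$. The function $\partial_{k_2}F(\cdot,k,c)-\partial_{k_1}F(\cdot,k,ic)$ belongs to $\mathcal N$, and by (1.2) it equals $e^{kz}(2i\bar c\beta+O(1/z))$. So it is $F(\cdot,k,2i\bar c\beta)$. In terms of $A$ and $B$ this reads
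$$-2ic\,\partial_{\bar k}A+2i\bar c\,\partial_kB=2i\bar c\,\beta A-2ic\,\overline\beta B .$$
Hence $\partial_{\bar k}A=\overline\beta B$ and $\partial_kB=\beta A$, which gives (4.2).

Let $f=u+iv$ and $f'=u'+iv'$ belong to $\mathcal N$. The form $u\,dv'-u'\,dv$ is closed, and its integral along $b\Delta$ vanishes because $\Lambda$ is symmetric. Thus $\operatorname{Im}\int_{|z|=R}f\,df'=0$. Take $f=F(\cdot,k,c)$ and $f'=F(\cdot,-k,c')$, and compute the integral from (1.2). The result is
$$\operatorname{Re}\Big[k\Big(cc'\big(a(k)+a(-k)\big)+c\,\overline{c'}\beta(-k)+\bar c\,c'\beta(k)\Big)\Big]=0 .$$
Adding the same identity for $(ic,ic')$ removes the first term, and (4.3) follows. ∎

## 5. Construction of a conductivity on the plane

From now until the proof of the only if part we assume (i) and (ii). The next proposition uses only that $\beta$ is smooth, rapidly decreasing and satisfies (4.3).

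**Proposition 5.1** *For every $w\in\mathbb C$ the equations (4.2) have unique solutions $U_\pm(w,\cdot)$ such that $U_\pm(w,0)=1$ and $e^{-kw}U_\pm$ is bounded. They are smooth in $(w,k)$, and*
$$e^{-kw}U_\pm(w,k)\to\alpha_\pm(w)\qquad(k\to\infty),$$
*where $\alpha_\pm$ are smooth positive functions. Put $\tau=\alpha_-/\alpha_+$. Then the functions*
$$g_{k,c}(w)=\operatorname{Re}(cU_+(w,k))+i\operatorname{Im}(cU_-(w,k))$$
*are $\tau$-holomorphic on $\mathbb C$. The function $g=\partial_tg_{t,1}|_{t=0}$, where $t$ is real, has positive Jacobian everywhere.*

**Proof.** Put $e_k(w)=\exp(\overline{kw}-kw)$, a function of modulus one. In terms of $m=e^{-kw}U$ the equations become
$$\partial_{\bar k}m=q_w\overline m,\qquad q_w(k)=\pm\overline{\beta(k)}\,e_k(w).$$
By (2.1) and Liouville's theorem, a bounded solution has the form $\alpha e^s$ with $\alpha=m(\infty)$. So it is either zero-free or identically zero, and it satisfies
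$$m-\mathcal C(q_w\overline m)=\alpha .$$
The left side is a compact perturbation of the identity on the space of continuous functions on the Riemann sphere. It is injective by what was just said, hence invertible. So there is exactly one bounded solution for each $\alpha$, and the real linear map $\alpha\mapsto m(0)$ is bijective. This gives $U_\pm=e^{kw}m_\pm$ and shows that $\alpha_\pm\neq0$.

By (ii), $q_w$ depends smoothly on $w$ in $L^1\cap L^\infty$. Therefore $m_\pm$ depends smoothly on $w$ in the supremum norm, and $\alpha_\pm$ is smooth. Elliptic regularity in $k$ gives joint smoothness.

We next show that $\alpha_\pm>0$. Let $U=U_\pm(w,\cdot)$ and $Y(k)=U(-k)/k$. By (4.3), $\partial_{\bar k}Y=\pm\beta\overline Y$ for $k\ne0$. Hence
$$\partial_{\bar k}(UY)=\pm2\operatorname{Re}(\beta U\overline Y)$$
is real. Apply Stokes' theorem to $UY=m_\pm(k)m_\pm(-k)/k$ on $\varepsilon<|k|<1/\varepsilon$ and let $\varepsilon\to0$. We find that $\alpha_\pm^2-1$ is real. The same holds with $t\beta$ in place of $\beta$, for $0\le t\le1$. The corresponding $\alpha_\pm$ depends continuously on $t$, never vanishes, has a real square, and equals $1$ at $t=0$. So it is positive.

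For $\xi\in\mathbb C$ let $D_\xi$ be the real directional derivative with respect to $w$ in the direction $\xi$. The function $D_\xi U_\pm$ solves the same equation in $k$ as $U_\pm$. It vanishes at $k=0$, and
$$e^{-kw}D_\xi U_\pm=\xi km_\pm+D_\xi m_\pm=\xi\alpha_\pm k+o(|k|)\qquad(k\to\infty). \tag{5.1}$$
Since $\tau(w)$ is real, $Z=iD_\xi U_--\tau D_{i\xi}U_+$ solves (4.2) with the plus sign. We have $Z(0)=0$, and $e^{-kw}Z=o(|k|)$ by (5.1). So $Z\equiv0$ by (2.1). For $g_{k,c}=u+iv$ this gives $D_\xi v=-\tau D_{i\xi}u$ for all $\xi$, which is the equation $\nabla v=J\tau\nabla u$.

Finally let $\xi\ne0$. By (5.1) and (2.1), $D_\xi U_+=\xi\alpha_+k\,e^{kw+s(k)}$ with $s$ continuous. Hence $\lambda(\xi)=\partial_tD_\xi U_+(w,t)|_{t=0}$ is not zero. The real linear map $\lambda$ is therefore onto $\mathbb C$. As $D_\xi\operatorname{Re}g=\operatorname{Re}\lambda(\xi)$, the gradient of $\operatorname{Re}g$ does not vanish. The function $g$ is $\tau$-holomorphic, so its Jacobian is $\tau|\nabla\operatorname{Re}g|^2>0$. ∎

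**Proposition 5.2** *The map $g$ is a diffeomorphism of $\mathbb C$. There is a smooth map $\Phi\colon\{|z|\ge1\}\to\mathbb C$ such that*
$$F(z,k,c)=g_{k,c}(\Phi(z))\qquad(|z|\ge1,\ k,c\in\mathbb C). \tag{5.2}$$

**Proof.** Fix $z$ with $|z|>1$. By (4.2) and (2.1), $W_\pm(z,\cdot)=e^{s_\pm}h_\pm$ with $h_\pm$ entire. These entire functions have no zeros by Proposition 4.1, and they are of exponential type by Proposition 3.4. So $h_\pm(k)=c_\pm e^{kw_\pm}$ with $c_\pm\ne0$.

The quotient $W_+/W_-$ takes its values in the right half plane, which is possible only if $w_+=w_-$. Denote the common value by $\Phi(z)$. The uniqueness in Proposition 5.1 gives $W_\pm(z,k)=U_\pm(\Phi(z),k)$. By (4.1) we obtain (5.2) for $|z|>1$.

Since $\alpha_\pm>0$, it follows that for fixed $z$
$$\log|F(z,k,1)|=\operatorname{Re}k\Phi(z)+O(1)\qquad(k\to\infty). \tag{5.3}$$
Put $k=t\kappa$ with $|\kappa|=1$, divide by $t$, and let $t\to+\infty$. By (3.2), on $|z|>2R$ the function $\operatorname{Re}\kappa\Phi$ is a locally bounded pointwise limit of harmonic functions. So $\Phi$ is continuous there, and (3.2) also gives $|\Phi(z)-z|\le2R^2/|z|$.

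Let $G=\partial_tF(\cdot,t,1)|_{t=0}$. Then $G\in\mathcal N$, $G(z)=z+O(1)$ at infinity, and $G=g\circ\Phi$ on $|z|>1$. For large $w$, Brouwer's theorem applied to $z\mapsto w+z-\Phi(z)$ gives a point $z$ with $|z-w|\le1$ and $\Phi(z)=w$. Hence $g(w)\to\infty$ as $w\to\infty$.

Thus $g$ is a proper local diffeomorphism of the plane, and so a diffeomorphism. Consequently $\Phi=g^{-1}\circ G$ extends smoothly to $|z|\ge1$, and (5.2) persists by continuity. ∎

## 6. Completion of the proof of Theorem 1.1

**Proof of the if part.** The function $\partial_t^nF(\cdot,t,c)|_{t=0}$ belongs to $\mathcal N$ and equals $cz^n+O(z^{n-1})$ at infinity. By induction on the degree and the uniqueness in Proposition 3.2, these functions span over $\mathbb R$ all $f_p$ with $p$ a polynomial. Differentiating (5.2), we find for every polynomial $p$ a $\tau$-holomorphic function $\tilde f_p$ on $\mathbb C$ with
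$$f_p=\tilde f_p\circ\Phi\quad\text{on } b\Delta. \tag{6.1}$$

If $\Phi$ took the same value at two points of $b\Delta$, so would every $\operatorname{Re}f_p$. If $\partial_\theta\Phi$ vanished at a point, so would every $\partial_\theta\operatorname{Re}f_p$. The density in Proposition 3.2 rules out both. So $\Phi|_{b\Delta}$ parametrizes a smooth Jordan curve. The curve is positively oriented, because $g$ preserves orientation and, by (i), $G=g\circ\Phi$ has no negative winding numbers.

Extend $\Phi|_{b\Delta}$ to an orientation preserving diffeomorphism $\tilde\Phi$ of $\overline\Delta$ onto the closed domain bounded by this curve, and put $\sigma=\tilde\Phi^*\tau$. By (6.1), each $f_p|_{b\Delta}=u+iv$ has the $\sigma$-holomorphic extension $\tilde f_p\circ\tilde\Phi$ to $\overline\Delta$. Hence
$$\Lambda_\sigma u=\partial_\theta v=\Lambda u$$
for a dense set of functions $u$, and so $\Lambda=\Lambda_\sigma$.

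If (iii) holds, then by (5.3) the function $\operatorname{Re}k(\Phi(z)-z)$ is bounded above in $k$. So $\Phi(z)\equiv z$. We may then take $\tilde\Phi$ to be the identity, and $\sigma=\tau$ is scalar.

**Proof of the only if part.** Let $\Lambda=\Lambda_\sigma$. Condition (i) was verified in Section 2. The rapid decrease of scattering data of smooth potentials is known [BC, Su], and we include a short proof in our notation.

Let $\sigma'$ be as in Proposition 2.1. By (1.1), $F(\cdot,k,c)$ extends to a $\sigma'$-holomorphic function on $\mathbb C$. In global isothermal coordinates [Sy] we have $\sigma'=\Psi^*\rho$. Here $\rho$ is scalar and equals $1$ near infinity, and $\Psi$ is a diffeomorphism of $\mathbb C$, holomorphic near infinity, with $\Psi(z)=z+O(1/z)$. If $\sigma$ is scalar, we take $\Psi$ to be the identity.

Write $F=(u+iv)\circ\Psi$. The $\rho$-holomorphic function $u+iv$ has an expansion of the form (1.2), possibly with a different $a(k)$ but with the same $\beta(k)$. Put
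$$m=e^{-kw}(\rho^{1/2}u+i\rho^{-1/2}v),\qquad q=\tfrac12\bar\partial\log\rho\in C_c^\infty(\mathbb C).$$
Then $\bar\partial m=qe_k\overline m$ in the variable $w$. So $m=c+T_km$, where $T_km=\mathcal C(qe_k\overline m)$.

Let $K$ be a closed disc containing the support of $q$ in its interior. We claim that for every $N$ the norm of $T_k^2$ on $C^N(K)$ tends to zero as $k\to\infty$. We have
$$T_k^2m=\mathcal C\Big(q\,\Big[\frac{e_k}{\pi\bar w}*(\bar q\,m)\Big]\Big).$$
Derivatives commute with convolutions. So each derivative of $T_k^2m$ of order at most $N$ is a finite sum of terms $\int M_k(w,x)\,q_2(x)\,\partial^jm(x)\,dS(x)$, where $|j|\le N$, the functions $q_1,q_2$ are derivatives of $q,\bar q$, and
$$M_k(w,x)=\frac1{\pi^2}\int\frac{q_1(y)\,e_k(y-x)}{(w-y)\,\overline{(y-x)}}\,dS(y).$$
On $K\times K$ these kernels are bounded by $C(1+|\log|w-x||)$, independently of $k$. By the Riemann-Lebesgue lemma they tend to zero uniformly for $|w-x|\ge\varepsilon$. This proves the claim.

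It follows that $m_1=(I-T_k^2)^{-1}1$ is bounded in $C^N(K)$ for large $k$. Since $T_k$ is conjugate linear, $m=cm_1+\bar c\,T_km_1$. The coefficient of $\bar c/w$ in $c+T_km$ is therefore
$$\beta(k)=\frac1\pi\int q\,e_k\,\overline{m_1}\,dS .$$
Integrating by parts $N$ times gives (ii). Moreover, $m$ is bounded on $\mathbb C$ uniformly for large $k$, which gives (iii) when $\Psi$ is the identity. Theorem 1.1 is proved. ∎

## 7. A remark

Condition (ii) does not follow from (i). Let $\sigma_0=2$ on $|z|<1/2$ and $\sigma_0=1$ elsewhere. Then $\Lambda_{\sigma_0}-\Lambda_1$ is smoothing, and (i) holds because $\sigma_0$-holomorphic functions are quasiregular. By [ALP], every conductivity with the same operator arises from $\sigma_0$ by a quasiconformal change of variables. Its determinant then has exactly the essential values $1$ and $4$, so it cannot be smooth.

Theorem 1.1 does not describe the range for bounded measurable conductivities. They all satisfy (i), and I do not know what should replace (ii) for them.
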